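\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\RP}{{\mathbb{RP}}}
\newcommand{\G}{{\mathcal{G}}}
\newcommand{\gl}{{\mathfrak{gl}}}
\newcommand{\tr}{{\operatorname{tr}}}
\newcommand{\GL}{{\operatorname{GL}}}
\newcommand{\SL}{{\operatorname{SL}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Secondary classes of foliated vector bundles]{Independence of secondary characteristic classes of foliated vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
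\subjclass[2020]{Primary 57R32; Secondary 17B56, 57R20}

\begin{document}

\begin{abstract}
A real vector bundle of rank $N$ that is flat along the leaves of a foliation of codimension $q$ has secondary characteristic classes, which come from the cohomology of a truncated Weil algebra. We prove that all Vey basis classes whose exterior generators have index at most $N-4q$ are linearly independent. This includes the rigid classes, and there is no restriction on the degree. The main step is to show that a flat bundle with a nonzero Borel class of weight $j$ can bound in codimension $j$. We obtain a similar result for trivialized bundles, and we determine which of these classes are invariant under deformations. As an application, the entire Gelfand-Fuks cohomology of formal vector fields in $q$ variables is detected by real foliated bundles of codimension $q$.
\end{abstract}

\maketitle

\section{Introduction}

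The theory of secondary classes of foliations began with the vanishing theorem of Bott \cite{Bott} and the invariant of Godbillon and Vey \cite{GV}. Soon afterwards these classes were identified with the cohomology of the Lie algebra of formal vector fields, which had been computed by Gelfand and Fuks \cite{GF}, see \cite{BH}. Kamber and Tondeur \cite{KT} extended the construction from the normal bundle to every \emph{foliated bundle}, that is, a bundle with a flat connection along the leaves. For a foliated bundle of rank $N$ over a foliation of codimension $q$ on $M$, they defined a homomorphism
\[
\Delta: H^*\big(W(\gl_N, O_N)_q\big) \rightarrow H^*(M; \R)
\]
from the cohomology of the truncated relative Weil algebra. If the bundle is trivialized, $\Delta$ is defined on $H^*(W(\gl_N)_q)$. The basic question is whether the resulting characteristic classes are linearly independent.

For $q=0$ the bundles are flat, and the answer is positive because $\SL_N(\R)$ has cocompact lattices \cite{Borel}. For $q>0$, many classes were shown to be independent by means of locally homogeneous foliations, see Kamber and Tondeur \cite{KT2} and Baker \cite{Baker}. Others were shown to vary continuously by Thurston \cite{Thurston} and Heitsch \cite{Heitsch2}. The \emph{rigid} classes, which are constant under deformations \cite{Heitsch1}, have been much harder to detect. Hurder \cite{Hurder1, Hurder2} found nonzero rigid classes of framed foliations, starting from Pontryagin classes. We know of no published method for the rigid classes built from the Chern forms of odd weight, which are exact on real bundles.

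In this paper we answer the question for all classes except those involving the last few exterior generators. The number of excluded generators depends on $q$ but not on $N$. The source of $\Delta$ has a basis of monomials $\tau_I s_J$, due to Vey, where $s_j$ is the trace of the $j$-th power of the curvature and $\tau_i$ is the transgression of $s_i$.

\begin{theorem}\label{theorem:intro}
Let $q \geq 1$ and $N \geq 4q$. There is a smooth foliation of codimension $q$ with a real foliated bundle of rank $N$, such that $\Delta$ is injective on the span of all Vey classes
\[
\tau_I s_J \in H^*\big(W(\gl_N, O_N)_q\big) \quad \text{with} \quad I \subset \{1, \dots, N-4q\}.
\]
In particular, $\Delta$ is injective in degrees at most $2N-8q$. The same statements hold for trivialized bundles and $H^*(W(\gl_N)_q)$, with $4q$ replaced by a constant that depends only on $q$.
\end{theorem}

The manifold in this theorem is allowed to be open and disconnected. We do not decide the independence of the remaining classes. Nor do we settle the corresponding question for normal bundles, where $N=q$.

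Here is an outline of the proof. For each $j$ we construct a compact manifold $D_j$ of dimension $2j$, with a bundle that depends on $j$ transverse coordinates and is flat near the boundary, such that
\[
\int_{D_j} s_j \neq 0.
\]
For odd $j$ this integral is a Borel regulator of the boundary. It arises from a deformation, in codimension $j$, between the even and the odd exterior powers of a flat bundle of rank $j$. The natural cycle for a class $\tau_i s_{j_1} \cdots s_{j_l}$ is then
\[
\partial\, (D_i \times D_{j_1} \times \dots \times D_{j_l}).
\]
Cycles of this shape are familiar from higher Whitehead products \cite{Porter} and moment-angle complexes \cite{BP}, and Whitehead products were applied to secondary classes in \cite{Hurder1}. Our cycle involves more than $q$ transverse coordinates, but at most $q$ of them are in use at any one point. We consider all ways of placing these coordinates in $\R^q$ at once, and obtain a cycle of codimension $q$ with the same characteristic numbers. The remaining factors $\tau_i$ are supplied by a flat direct summand.

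We recall foliated bundles and the Vey basis in Section \ref{section:background}. The reduction of codimension is carried out in Section \ref{section:gluing}, and the manifolds $D_j$ are constructed in Section \ref{section:blocks}. In Section \ref{section:rank} we lower the rank using homological stability. We prove the main theorem in Section \ref{section:main}, and we discuss Gelfand-Fuks cohomology and rigidity in Section \ref{section:applications}.

\section{Foliated bundles and truncated Weil algebras}\label{section:background}

It is convenient to allow singular foliations in the sense of Haefliger \cite{Haefliger}. Let $\G_{N,q}$ be the \'etale groupoid whose objects are the points of $\R^q$, and whose arrows with source $x$ are the pairs $(\gamma, g)$ of germs at $x$, where $\gamma$ is a local diffeomorphism and $g$ is a smooth function with values in $\GL_N(\R)$. The composition is
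\[
(\gamma, g)(\gamma', g') = (\gamma \circ \gamma',\, (g \circ \gamma')\, g').
\]

\begin{definition}
A \emph{$q$-bundle} of rank $N$ on a manifold $M$ is a cocycle with values in $\G_{N,q}$. It consists of an open cover $\{U_\alpha\}$, smooth maps $f_\alpha: U_\alpha \rightarrow \R^q$, and continuous families of arrows $(\gamma_{\alpha\beta}, g_{\alpha\beta})$ from $f_\beta(x)$ to $f_\alpha(x)$, for $x \in U_\alpha \cap U_\beta$, which satisfy the cocycle condition. It is \emph{flat outside} a closed set $K$ if, on $M \setminus K$, all $f_\alpha$ vanish, all $\gamma_{\alpha\beta}$ are identity germs, and all $g_{\alpha\beta}$ are constant germs.
\end{definition}

The underlying vector bundle has transition functions $g_{\alpha\beta} \circ f_\beta$. When the $f_\alpha$ are submersions, we get a foliation with a foliated bundle. Conversely, the graph construction of \cite{Haefliger} extends any $q$-bundle on $M$ to a foliated bundle on a neighbourhood of the zero section in a vector bundle of rank $q$ over $M$. The $g_{\alpha\beta}$ extend together with the $\gamma_{\alpha\beta}$, since both are germs on $\R^q$. Thus it suffices to prove Theorem \ref{theorem:intro} for $q$-bundles.

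A connection $\nabla$ on a $q$-bundle is \emph{adapted} if, on each $U_\alpha$, the entries of its matrix lie in the ideal generated by the components of $df_\alpha$. Adapted connections exist by a partition of unity. The entries of the curvature $\Omega$ lie in the same ideal, so any product of $q+1$ of them is zero. We set $s_j = \tr\, \Omega^j$ and give it weight $j$.

We treat two cases together.
\begin{itemize}
\item In the \emph{metric case}, $T$ is the set of odd positive integers and $\nabla_0$ is a metric connection.
\item In the \emph{framed case}, the vector bundle is trivialized, $T$ is the set of all positive integers, and $\nabla_0$ is the trivial connection.
\end{itemize}
Let $\Omega_t$ be the curvature of $(1-t)\nabla_0 + t\nabla$. For $i \in T$, the form
\[
\tau_i = i \int_0^1 \tr \big( (\nabla - \nabla_0)\, \Omega_t^{\,i-1} \big)\, dt
\]
satisfies $d\tau_i = s_i$. These forms define a homomorphism to the de Rham complex of $M$ from the differential graded algebra
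\[
W_{N,q} = \Lambda(\tau_i \mid i \in T,\ i \leq N) \otimes \R[s_1, \dots, s_N] / (\text{weight} > q), \qquad d\tau_i = s_i.
\]
The cohomology of $W_{N,q}$ is that of $W(\gl_N, O_N)_q$ in the metric case and that of $W(\gl_N)_q$ in the framed case. The induced map on cohomology is $\Delta$, and it does not depend on the connections or the metric \cite{KT}. We use power sums instead of the usual Chern polynomials because \emph{the forms $s_j$ and $\tau_i$ are additive under direct sums}.

For a set $I = \{i_1 < \dots < i_m\} \subset T$ and a multiset $J = \{j_1, \dots, j_l\}$, write $\tau_I s_J$ for the corresponding monomial, and put $|J| = j_1 + \dots + j_l$. We call $m+l$ the \emph{length} of $\tau_I s_J$.

\begin{proposition}[Vey, see \cite{Godbillon, KT}]\label{proposition:Vey}
A basis of $H^*(W_{N,q})$ is formed by the monomials $\tau_I s_J$ of $W_{N,q}$ with $|J| \leq q$ which satisfy one of the following conditions:
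\begin{enumerate}
\item $I$ is empty, and no element of $J$ belongs to $T$;
\item $I$ is not empty, $i_1 + |J| > q$, and $i_1 \leq j$ for every $j \in J \cap T$.
\end{enumerate}
\end{proposition}

We call these the \emph{Vey monomials}. If $\tau_I s_J$ is a Vey monomial, then $\tau_K s_J$ is a cocycle for every $K \subset I$.

For a flat bundle, all $s_j$ vanish. In this case $\tau_i$ is represented by a nonzero constant multiple of $\tr\, \omega^{2i-1}$. Here $\omega$ is the connection form in the framed case, and its symmetric part in an orthonormal frame in the metric case. We will need the classical answer for $q=0$.

\begin{proposition}\label{proposition:flat}
For every $n \geq 0$ there is a closed manifold $Y$ with a flat bundle $F$ of rank $n$, and there are classes $y_K \in H_*(Y; \R)$, such that
\[
\langle \tau_{K'}(F), y_K \rangle = \delta_{K,K'} \qquad \text{for all} \ K, K' \subset T \cap \{1, \dots, n\}.
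\]
\end{proposition}

\begin{proof}
For $n=0$ take a point. For $n \geq 1$, the group $\GL_n^+(\R) = \SL_n(\R) \times \R_{>0}$ has a torsion-free cocompact lattice $\Gamma$ by \cite{Borel}. Let $Y$ be $\Gamma \backslash \GL_n^+(\R)$ in the framed case and $\Gamma \backslash \GL_n^+(\R)/SO_n$ in the metric case, with the standard flat bundle. The monomials $\tau_K$ are linearly independent in $H^*(\gl_n)$, respectively in $H^*(\gl_n, \mathfrak{so}_n)$. This algebra embeds in $H^*(Y;\R)$ by averaging over the compact quotient. Now choose dual homology classes.
\end{proof}

\section{Reduction of the codimension of a product}\label{section:gluing}

From now on $q \geq 1$. For $a = 1, \dots, k$, let $X_a$ be a manifold with a $j_a$-bundle $E_a$ which is flat outside a closed set $K_a$, and let $\nabla_a$ be an adapted connection. The external direct sum of these bundles has codimension $j_1 + \dots + j_k$. Consider the open set where at most $q$ transverse coordinates are in use:
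\[
Z = \Big\{ (x_1, \dots, x_k) \in X_1 \times \dots \times X_k \ \Big| \ \sum_{a:\ x_a \in K_a} j_a \leq q \Big\}.
\]

\begin{proposition}\label{proposition:gluing}
There is a manifold $M$ and a smooth map $p: M \rightarrow Z$ such that
\begin{enumerate}
\item $p_*: H_*(M; \Q) \rightarrow H_*(Z; \Q)$ is surjective;
\item $p^*(E_1 \oplus \dots \oplus E_k)$ is the underlying bundle of a $q$-bundle with block diagonal transition germs, and the connection $p^*(\nabla_1 \oplus \dots \oplus \nabla_k)$ is adapted to it.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $C_a$ be a set of $j_a$ labels for the transverse coordinates of $E_a$. For $S \subset \{1, \dots, k\}$, let $C_S$ be the disjoint union of the $C_a$ with $a \in S$. Let $V$ be the space of real matrices with rows indexed by $\{1, \dots, q\}$ and columns indexed by all the labels.

For an injection $\pi: C_S \rightarrow \{1, \dots, q\}$, let $V_\pi \subset V$ be the set of matrices in which, for every $c \in C_S$, the entry of column $c$ in row $\pi(c)$ is strictly larger than the other entries of that column. This set is open, convex and not empty. Define
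\[
U_{S,\pi} = \big\{ (x, v) \in Z \times V \ \big| \ x_a \notin K_a \ \text{for all} \ a \notin S, \ \ v \in V_\pi \big\}.
\]
Let $M \subset Z \times V$ be the union of these open sets, and let $p$ be the projection.

(1) For $x \in Z$, put $S(x) = \{a \mid x_a \in K_a\}$. The fibre $p^{-1}(x)$ is the disjoint union of the sets $V_\pi$ over all injections $\pi: C_{S(x)} \rightarrow \{1, \dots, q\}$. Such injections exist by the definition of $Z$. The symmetric group $\mathfrak{S}_q$ acts on $M$ over $Z$ by permuting the rows, and it permutes the components of each fibre transitively. Hence the $\mathfrak{S}_q$-invariant part of the rational homology of each fibre is that of a point.

Since $p$ is a submersion, integration along the fibres gives an $\mathfrak{S}_q$-equivariant map
\[
Rp_!\, \mathrm{or}_p\, [\dim V] \rightarrow \Q_Z,
\]
where $\mathrm{or}_p$ is the relative orientation sheaf. On the stalk at $x$ it is the augmentation of $H_*(p^{-1}(x); \Q)$. Therefore it is a quasi-isomorphism on the invariant summand. Taking cohomology with compact supports and using Poincar\'e duality, we obtain $H_*(M; \Q)^{\mathfrak{S}_q} \cong H_*(Z; \Q)$.

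(2) Let $\alpha = (\alpha_1, \dots, \alpha_k)$ be a choice of one chart for each $E_a$, and let $U_{S,\pi,\alpha}$ be the part of $U_{S,\pi}$ lying over the product of these charts. Define $f: U_{S,\pi,\alpha} \rightarrow \R^q$ by placing $f_{\alpha_a}(x_a)$ in the coordinates $\pi(C_a)$ for each $a \in S$, and zero in all other coordinates.

Suppose that $U_{S,\pi,\alpha}$ meets $U_{S',\pi',\beta}$. Then $\pi$ and $\pi'$ agree on $C_{S \cap S'}$, and on the intersection we have $x_a \notin K_a$ for all $a \notin S \cap S'$. Let the transition diffeomorphism act by $\gamma_{\alpha_a \beta_a}$ on the coordinates $\pi(C_a)$ for $a \in S \cap S'$, and by the identity on the other coordinates. It carries one map $f$ to the other, since those other coordinates vanish for both maps.

Let the transition matrix be the direct sum of the germs $g_{\alpha_a \beta_a}$. For $a \in S \cap S'$ we view this germ as a function of the coordinates $\pi(C_a)$, and for the other $a$ it is constant. On a triple intersection, a factor with $a \notin S \cap S' \cap S''$ contributes only identity germs and constant matrices, wherever it is placed. So the cocycle condition follows from the cocycle conditions for the $E_a$.

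Finally, on $U_{S,\pi,\alpha}$ the matrix of $\nabla_a$ lies in the ideal generated by $df$ if $a \in S$, and it is zero if $a \notin S$. Thus the direct sum connection is adapted.
\end{proof}

We will apply this to compact manifolds with boundary, with $K_a$ in the interior. To do so, we first attach open collars.

\section{Borel classes and cobordisms of flat bundles}\label{section:blocks}

\begin{definition}
A \emph{block of weight $j$} is a compact oriented manifold $D_j$ of dimension $2j$ with a $j$-bundle, flat outside a compact subset of the interior, such that
\[
\int_{D_j} s_j \neq 0.
\]
If $j \notin T$, we require $D_j$ to be closed. In the framed case, we require the vector bundle to be trivialized.
\end{definition}

\begin{theorem}\label{theorem:blocks}
In both cases, blocks of weight $j$ exist for all $j \geq 1$.
\end{theorem}

In the framed case it is enough to construct a bundle whose rational Pontryagin classes vanish. Such a bundle has finite order in reduced $KO$-theory. So a direct sum of several copies of it and of a trivial bundle is trivial, and this operation multiplies the integral of $s_j$ by a positive integer.

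\subsection{Even weight}

Let $L$ be the complex line bundle on $\R^2/\Z^2$ defined by the identifications
\[
(x, y, z) \sim (x+1, y, z) \sim (x, y+1, e^{2\pi i x} z).
\]
Its transition functions depend only on $x$, and its first Chern class generates $H^2$. On the product of $j$ such tori we get line bundles $L_1, \dots, L_j$ with Chern classes $\xi_1, \dots, \xi_j$, where $\xi_a^2 = 0$. Let $E$ be the direct sum of the bundles $L_1^{e_1} \otimes \dots \otimes L_j^{e_j}$ over all $e \in \{\pm 1\}^j$ with $e_1 \cdots e_j = 1$. Then
\[
\operatorname{ch} E = \sum_{e} \prod_{a=1}^j (1 + e_a \xi_a) = 2^{j-1} (1 + \xi_1 \cdots \xi_j).
\]
The underlying real bundle $E_\R$ is a $j$-bundle. For even $j$ we have $\overline{E} \cong E$, so the Chern character of $E_\R \otimes \C$ is $2^j (1 + \xi_1 \cdots \xi_j)$. This gives a block in the metric case.

In the framed case, pull $E_\R$ back by a smooth self-map of the torus which is homotopic to the identity and constant on a ball, and remove a smaller open ball. With a suitable choice of charts the result is flat near the boundary, and its rational Pontryagin classes vanish.

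\subsection{Odd weight}

Let $j$ be odd. For a vector bundle $E$, write $\Lambda^+ E$ and $\Lambda^- E$ for the sums of its even and of its odd exterior powers. A nowhere vanishing section $e$ of a Euclidean bundle $E$ defines the isomorphism
\begin{equation}\label{equation:Clifford}
e \wedge (\,\cdot\,) + \iota_e: \ \Lambda^+ E \rightarrow \Lambda^- E,
\end{equation}
which is familiar from the Thom class in $K$-theory \cite{ABS}. Nevertheless, the flat structures on these two bundles have different Borel classes.

\begin{lemma}\label{lemma:exterior}
If $E$ is a flat bundle of rank $j$, then $\tau_j(\Lambda^+ E) - \tau_j(\Lambda^- E) = -(j-1)!\, \tau_j(E)$ in cohomology.
\end{lemma}

\begin{proof}
Let $\phi(A)$ be the trace of the $j$-th power of $A \in \gl_j$ acting on $\Lambda^+ \R^j$, minus the same trace on $\Lambda^- \R^j$. The difference of the two characters at $e^A$ is $\det(1 - e^A)$. Comparing the terms of degree $j$ and using Newton's identities, we get
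\[
\phi(A) = (-1)^j j!\, \det A \equiv -(j-1)!\, \tr\, A^j
\]
modulo products of invariant polynomials of positive degree. Up to a fixed constant, the left-hand side of the lemma is the polarization $\phi(\omega, \omega^2, \dots, \omega^2)$. This expression vanishes on products, because $\tr\, \omega^{2m} = 0$ for $m \geq 1$.
\end{proof}

By a \emph{pair} on a manifold we mean a flat bundle $E$ of rank $j$ together with a smooth line subbundle $L \subset E$, which need not be flat. The \emph{trivial pair} is the trivial flat bundle with a constant line.

\begin{lemma}\label{lemma:bordism}
There is a closed oriented manifold $\Sigma$ of dimension $2j-1$ with a pair $(E, L)$ such that $\int_\Sigma \tau_j(E) \neq 0$, and there is an oriented cobordism $X$ from a copy $\Sigma_0$ of $\Sigma$ to two copies $\Sigma_1 \sqcup \Sigma_2$, carrying pairs $(E_1, L_1)$ and $(E_2, L_2)$ with the following restrictions:
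\[
\begin{array}{c|ccc}
 & \Sigma_0 & \Sigma_1 & \Sigma_2 \\ \hline
(E_1, L_1) & (E,L) & (E,L) & \text{trivial} \\
(E_2, L_2) & (E,L) & \text{trivial} & (E,L)
\end{array}
\]
\end{lemma}

\begin{proof}
For $j \geq 3$, let $G$ be the discrete group $\SL_j(\Q)$. The theorem of Borel and Yang \cite{BY} states that restriction is an isomorphism from the continuous real cohomology of $\SL_j(\R)$ to $H^*(G; \R)$. As $j$ is odd, this gives
\[
H^*(G; \R) = \Lambda(\tau_3, \tau_5, \dots, \tau_j).
\]
For $j=1$, let $G \subset \GL_1(\R)$ be generated by $2$, so that $H^*(G;\R) = \Lambda(\tau_1)$.

Let $P = EG \times_G \RP^{j-1}$. Since $j-1$ is even, $\RP^{j-1}$ is rationally acyclic, and $P$ has the same rational cohomology as $G$. The class $\tau_j$ is indecomposable, so there is $y \in H_{2j-1}(P; \Q)$ with $\langle \tau_j, y \rangle \neq 0$ on which all products of classes of positive degree vanish. Its image under the diagonal map is then
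\begin{equation}\label{equation:primitive}
y \times 1 + 1 \times y \in H_{2j-1}(P \times P; \Q).
\end{equation}

Rational framed bordism coincides with rational homology. Hence a nonzero multiple of $y$ is represented by a stably framed manifold $\varphi: \Sigma \rightarrow P$. By (\ref{equation:primitive}), after replacing $\Sigma$ with several copies of itself, the map $(\varphi, \varphi)$ is bordant in $P \times P$ to the disjoint union of $(\varphi, *)$ and $(*, \varphi)$. A map to $P$ gives a flat bundle with a continuous line subbundle. We smooth the line subbundles, first on $\Sigma$ and then on the bordism relative to its boundary.
\end{proof}

We now construct the block $D_j$. Assume that all the data on $X$ are products on collars of the boundary.

\smallskip
\emph{Step 1: two $j$-bundles on $X$.} In a local flat frame of $E_1$, the line $L_1$ is a map to $\RP^{j-1}$. Composing with affine charts, we obtain maps $h_\alpha$ to $\R^{j-1}$, which are related by germs of projective transformations. We take $f_\alpha = (h_\alpha, u)$, where the last coordinate $u$ is equal to zero on $X$, and the transition diffeomorphisms do not change $u$.

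Let $\varepsilon$ be the orientation bundle of $L_2$, a flat line bundle with holonomy $\pm 1$, and put $E' = E_2 \otimes \varepsilon$. The flat bundle $E'$ has the same forms $\tau_i$ as $E_2$, and it contains the oriented line $L_2 \otimes \varepsilon$. The constant transition matrices of $\Lambda^+ E'$ and of $\Lambda^- E'$, together with the maps $f_\alpha$, define two $j$-bundles on $X$. Both are flat near $\Sigma_2$, because the first pair is trivial there.

\smallskip
\emph{Step 2: a deformation along $\Sigma_0$.} On $\Sigma_0$ the two pairs coincide. Over each affine chart of $\RP^{j-1}$, choose a smooth frame of $\R^j$ whose first vector spans the tautological line. This gives local frames of $E'|_{\Sigma_0}$ which differ from the flat frames by functions of $h_\alpha$. With the signs fixed by the orientation of $L \otimes \varepsilon$, the new transition germs $g_{\alpha\beta}$ take values in the group
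\[
H = \left\{ \begin{pmatrix} \lambda & \mu \\ 0 & \nu \end{pmatrix} \ \middle| \ \lambda > 0, \ \nu \in \GL_{j-1}(\R) \right\}.
\]
Choose a smooth family of endomorphisms $\rho_u$ of $H$, for $u \in \R$, as follows. It is the identity for $u \leq 1/4$. As $u$ increases, we first multiply $\mu$ by a scalar going from $1$ to $0$, and then replace $\lambda$ with $\lambda^t$, where $t$ goes from $1$ to $0$. For $u \geq 3/4$ it sends the matrix above to $\operatorname{diag}(1, \nu)$.

Attach a collar $\Sigma_0 \times [0,1]$ to $X$, and call the result $\widehat{X}$. Extend the function $u$ over this collar so that it is $0$ near $X$ and $1$ near the new boundary component $\widehat{\Sigma}_0$. The germs $\rho_u(g_{\alpha\beta})$ are functions of the $j$ coordinates $(h_\beta, u)$, and they form a cocycle. So they extend $E'$ to a $j$-bundle $\widehat{E}$ on $\widehat{X}$.

\smallskip
\emph{Step 3: doubling.} Near $\widehat{\Sigma}_0$, the transition germs of $\widehat{E}$ have the form $\operatorname{diag}(1, \nu)$. The same holds near $\Sigma_1$, where the second pair is trivial. The constant linear map (\ref{equation:Clifford}), with $e$ the first basis vector, commutes with these germs. Therefore the $j$-bundles $\Lambda^+ \widehat{E}$ and $\Lambda^- \widehat{E}$ are isomorphic near $\widehat{\Sigma}_0 \sqcup \Sigma_1$.

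Let $D_j$ be the double of $\widehat{X}$ along $\widehat{\Sigma}_0 \sqcup \Sigma_1$, with $\Lambda^+ \widehat{E}$ on one half and $\Lambda^- \widehat{E}$ on the other, glued by this isomorphism. Its boundary consists of two oppositely oriented copies of $\Sigma_2$, near which the $j$-bundle is flat. By Stokes' theorem and Lemma \ref{lemma:exterior},
\begin{equation}\label{equation:regulator}
\int_{D_j} s_j = \pm \int_{\Sigma_2} \big( \tau_j(\Lambda^+ E') - \tau_j(\Lambda^- E') \big) = \mp (j-1)! \int_\Sigma \tau_j(E) \neq 0.
\end{equation}

For the framed case, note that the oriented line in $\widehat{E}$ is defined on all of $\widehat{X}$. So the gluing map extends over $\widehat{X}$ as an isomorphism (\ref{equation:Clifford}) of vector bundles, and the vector bundle on $D_j$ is the pullback of $\Lambda^+ \widehat{E}$ under the folding map. As $\widehat{X}$ deformation retracts to $X$, where this bundle is flat, its rational Pontryagin classes vanish. This completes the proof of Theorem \ref{theorem:blocks}.

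\begin{remark}\label{remark:weightone}
For $j=1$ the construction gives a real line bundle with positive transition germs, which is therefore trivial as a vector bundle. Raising these germs to a real power $t$ multiplies $\int_{D_1} s_1$ by $t$.
\end{remark}

\section{Reduction of the rank}\label{section:rank}

The ranks of our blocks are exponential in $j$. The next lemma gives the linear bound in Theorem \ref{theorem:intro}. The forms $\tau_i$ and $s_j$ are defined for bundles of every rank, and they do not change when a trivial summand is added.

\begin{lemma}\label{lemma:rank}
Consider the metric case. Given a $q$-bundle on $M$, a class $z \in H_m(M; \Q)$ and an integer $r \geq m$, there is a $q$-bundle of rank $r$ on a manifold $M'$ and a class $z' \in H_m(M'; \Q)$, such that every cocycle $\tau_K s_J$ takes the same value on $z$ and on $z'$.
\end{lemma}

\begin{proof}
Let $R$ be the rank of the given bundle. We may assume that $R > r$. Let $B_R$ be the classifying space of $\G_{R,q}$. By Moerdijk's theorem \cite{Moerdijk}, the cohomology of the classifying space of an \'etale groupoid is its equivariant sheaf cohomology.

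Let $\Gamma_q$ be the groupoid of germs of diffeomorphisms of $\R^q$, and let $\mathcal{O}$ be the sheaf of smooth functions on $\R^q$. A $\G_{R,q}$-equivariant sheaf is a $\Gamma_q$-equivariant sheaf with a compatible action of $\GL_R(\mathcal{O})$. By change of rings,
\[
H^*(B_R; \Q) = \operatorname{Ext}^*_{\Gamma_q}(\mathcal{C}_R, \Q),
\]
where $\mathcal{C}_R$ is the rational bar complex of the sheaf of groups $\GL_R(\mathcal{O})$.

For a local ring $A$ with infinite residue field, the map $H_i(\GL_r(A)) \rightarrow H_i(\GL_R(A))$ is an isomorphism for $i \leq r$, by the theorem of Nesterenko and Suslin \cite{NS}. This applies to the stalks of $\mathcal{O}$. So the cone of $\mathcal{C}_r \rightarrow \mathcal{C}_R$ has no homology sheaves in degrees at most $r$, and its $\operatorname{Ext}$ groups with $\Q$ vanish in those degrees. It follows that $H^m(B_R; \Q) \rightarrow H^m(B_r; \Q)$ is injective, and hence that $H_m(B_r; \Q) \rightarrow H_m(B_R; \Q)$ is surjective.

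Now use framed bordism again, together with Haefliger's classification of cocycles \cite{Haefliger}. A multiple of $z$ is represented by a closed manifold whose $q$-bundle is bordant to the sum of a $q$-bundle of rank $r$ and a trivial bundle. By Stokes' theorem the two have the same characteristic numbers.
\end{proof}

\section{Linear independence of the Vey classes}\label{section:main}

Fix a block $D_j$ with its connections for each $j \leq q$. To a Vey monomial $b = \tau_I s_J$, with $J = \{j_1, \dots, j_l\}$, we assign a cycle $z_b$ in a product of blocks and a subset $I_b \subset I$.

\begin{itemize}
\item[(A)] If $I$ is not empty and $i_1 \leq q$, put
\[
z_b = \partial\, (D_{i_1} \times D_{j_1} \times \dots \times D_{j_l}), \qquad I_b = I \setminus \{i_1\}.
\]
\item[(B)] Otherwise, put $z_b = D_{j_1} \times \dots \times D_{j_l}$ and $I_b = I$. Here no element of $J$ belongs to $T$, so $z_b$ is a closed manifold. It is a point if $J$ is empty.
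\end{itemize}
We equip each product with the direct sum of the bundles and connections of its factors.

\begin{lemma}\label{lemma:inZ}
The cycle $z_b$ lies in the set $Z$ of Proposition \ref{proposition:gluing}, and its dimension is less than $4q$.
\end{lemma}

\begin{proof}
In case (B) both claims follow from $|J| \leq q$. In case (A), on each face of $z_b$ one factor $D_j$ is replaced by its boundary. Then $j \in T$, so $j \geq i_1$ by the Vey condition. The remaining factors have total weight
\[
i_1 + |J| - j \leq |J| \leq q.
\]
The dimension is $2(i_1 + |J|) - 1 \leq 4q - 1$.
\end{proof}

For Vey monomials $b = \tau_I s_J$ and $b'$, define
\[
\kappa(b, b') = \int_{z_{b'}} \tau_{I \setminus I_{b'}}\, s_J \quad \text{if} \ I_{b'} \subset I, \qquad \kappa(b, b') = 0 \quad \text{otherwise}.
\]

\begin{lemma}\label{lemma:triangular}
We have $\kappa(b, b) \neq 0$. If $b \neq b'$ and $\kappa(b, b') \neq 0$, then $b$ is strictly longer than $b'$.
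\end{lemma}

\begin{proof}
Let $b' = \tau_{I'} s_{J'}$, and let $k$ be the number of blocks used in $z_{b'}$. The length of $b'$ is $k + \# I_{b'}$. Suppose that $\kappa(b, b') \neq 0$.

By additivity, each generator in the integrand is a sum of $k$ forms, one pulled back from each block. Each face of $z_{b'}$ is a product of $k$ manifolds of positive dimension. After expanding, a term can have a nonzero integral only if every factor receives at least one generator. Hence $b$ is at least as long as $b'$.

Suppose that the lengths are equal. Then every factor receives exactly one generator, whose degree is the dimension of that factor. So $D_j$ receives $s_j$, and $\partial D_j$ receives $\tau_j$. If $b'$ is of type (B), this gives $I = I'$ and $J = J'$. If $b'$ is of type (A), it gives
\[
I = I_{b'} \sqcup \{i\} \quad \text{for some} \ i, \qquad \{i\} \cup J = \{i'_1\} \cup J' \quad \text{as multisets}.
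\]
Thus the multisets $I \cup J$ and $I' \cup J'$ coincide. By the Vey conditions, their smallest element in $T$ is equal both to $i_1$ and to $i'_1$. So $i'_1 \in I$. Since $i'_1 \notin I_{b'}$, we get $i = i'_1$, and again $b = b'$.

It remains to compute $\kappa(b,b)$. In case (A), Stokes' theorem gives
\begin{equation}\label{equation:diagonal}
\kappa(b, b) = \int_{D_{i_1} \times D_{j_1} \times \dots \times D_{j_l}} s_{i_1} s_J = c \int_{D_{i_1}} s_{i_1} \prod_{a=1}^{l} \int_{D_{j_a}} s_{j_a} \neq 0.
\end{equation}
Here $c > 0$ is the number of weight-preserving bijections from the generators to the blocks. In case (B) the same formula holds without the factor $D_{i_1}$.
\end{proof}

We can now prove our main result, which contains Theorem \ref{theorem:intro}.

\begin{theorem}\label{theorem:main}
For each $q \geq 1$ there is an integer $r \geq q$ with the following property. For every $N \geq r$, there is a foliated bundle of rank $N$ over a foliation of codimension $q$ for which the classes $\Delta(\tau_I s_J)$ are linearly independent, where $\tau_I s_J$ runs over the Vey monomials with $I \subset \{1, \dots, N-r\}$. In the metric case one may take $r = 4q$.
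\end{theorem}

\begin{proof}
By Lemma \ref{lemma:inZ} and Proposition \ref{proposition:gluing}, for each Vey monomial $b'$ there is a manifold $M_{b'}$ with a $q$-bundle and a class $\tilde{z}_{b'} \in H_*(M_{b'}; \Q)$ which maps to the class of $z_{b'}$ in $Z$. The characteristic forms on $M_{b'}$ are pulled back from $Z$, where all forms $s_J$ of weight greater than $q$ vanish. So for every cocycle $\tau_K s_J$ we have
\begin{equation}\label{equation:values}
\langle \Delta(\tau_K s_J), \tilde{z}_{b'} \rangle = \int_{z_{b'}} \tau_K s_J.
\end{equation}

Only finitely many cycles $z_{b'}$ occur for a given $q$, and they do not depend on $N$. After adding trivial summands, we may assume that all these bundles have the same rank $r \geq q$, which depends only on $q$. In the metric case, Lemmas \ref{lemma:rank} and \ref{lemma:inZ} allow us to take $r = 4q$ while keeping (\ref{equation:values}).

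Let $Y$, $F$ and $y_K$ be given by Proposition \ref{proposition:flat} for $n = N-r$. The direct sum with the flat bundle $F$ is a $q$-bundle of rank $N$ on $M_{b'} \times Y$. Let $b = \tau_I s_J$ and $b'$ be two of the monomials in the statement. Since the $\tau_i$ are additive and $s_j(F) = 0$, on $M_{b'} \times Y$ we have
\[
\Delta(b) = \sum_{K \subset I} \pm\, \Delta(\tau_{I \setminus K}\, s_J) \times \tau_K(F).
\]
Therefore
\[
\langle \Delta(b), \ \tilde{z}_{b'} \times y_{I_{b'}} \rangle = \pm\, \kappa(b, b').
\]
If we order the monomials by length, then by Lemma \ref{lemma:triangular} this matrix is triangular with nonzero diagonal entries. So the classes $\Delta(b)$ are linearly independent on the disjoint union of the manifolds $M_{b'} \times Y$, which we multiply by Euclidean spaces to make their dimensions equal. The graph construction of Section \ref{section:background} turns this $q$-bundle into a foliated bundle.
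\end{proof}

A monomial containing $\tau_i$ with $i > N-r$ has degree greater than $2(N-r)$. This gives the range of injectivity stated in Theorem \ref{theorem:intro}.

\begin{remark}
The theorem goes well beyond that range. For $N \geq q$ we have
\[
W_{N,q} = W_{q,q} \otimes \Lambda(\tau_i \mid i \in T, \ q < i \leq N),
\]
with zero differential on the second factor. In the metric case with $N \geq 5q$, we exclude exactly $2q$ generators of this factor. So the image of $\Delta$ has dimension at least $4^{-q} \dim H^*(W_{N,q})$, and for fixed $q$ it contains classes whose degree is quadratic in $N$.
\end{remark}

\section{Applications}\label{section:applications}

\subsection{Gelfand-Fuks cohomology}

In the framed case, $H^*(W_{q,q})$ is the continuous cohomology of the Lie algebra of formal vector fields in $q$ variables. In the metric case it is the cohomology of this Lie algebra relative to $O_q$ \cite{GF, Godbillon}. These algebras are usually denoted by $H^*(W_q)$ and $H^*(WO_q)$. Taking $N = r+q$ in Theorem \ref{theorem:main}, we get the following corollary.

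\begin{corollary}
There is a real foliated bundle of rank $5q$ over a foliation of codimension $q$ whose characteristic homomorphism is injective on all of $H^*(WO_q)$. There is also a trivialized real foliated bundle over a foliation of codimension $q$ whose characteristic homomorphism is injective on all of $H^*(W_q)$.
\end{corollary}

Thus a universal linear relation among the secondary classes of foliations, if there is one, cannot hold for all foliated bundles. Its proof would have to use the rank of the normal bundle, or the fact that its transition functions are Jacobian matrices.

\subsection{Invariance under deformations}

A \emph{deformation} of a $q$-bundle on $M$ is a $(q+1)$-bundle on $M \times \R$ whose last transverse coordinate is the parameter $t \in \R$ and is preserved by the transition germs. In the framed case we also require a trivialization over $M \times \R$. A Vey monomial is called \emph{variable} if $I$ is not empty and $i_1 + |J| = q+1$. The other Vey monomials remain cocycles in $W_{N,q+1}$, so they are invariant under deformations. This is Heitsch's rigidity theorem \cite{Heitsch1}, and our construction gives a converse.

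\begin{corollary}
There is an integer $r$, depending only on $q$, with the following property. Let $N \geq r$, and let $w$ be a linear combination of Vey monomials with $I \subset \{1, \dots, N-r\}$. Then $\Delta(w)$ is invariant under all deformations of $q$-bundles of rank $N$ if and only if no variable monomial occurs in $w$.
\end{corollary}

\begin{proof}
Suppose that a variable monomial occurs in $w$, and let $b = \tau_I s_J$ be one of maximal length. Define $z_b$ and $I_b$ as in case (A), now also allowing $i_1 = q+1$, but replace $D_{i_1}$ with the product of $i_1$ copies of the surface $D_1$ of Remark \ref{remark:weightone}. If $L$ is the line bundle on $D_1$, equip this product with the external tensor product $L^t \otimes L \otimes \dots \otimes L$. The integral of $s_{i_1}$ over it is a nonzero multiple of $t$.

Apply Proposition \ref{proposition:gluing}, treating the copies of $D_1$ as separate factors. The total weight is $q+1$, so the cycle $z_b$ lies in $Z$. The transition germs are block diagonal, so we may form powers and tensor products of the line bundles after gluing. This gives a deformation on a fixed manifold, whose rank is bounded in terms of $q$. Add the flat bundle $F$ as in the proof of Theorem \ref{theorem:main}.

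Lemma \ref{lemma:triangular} applies, with the product of the surfaces counted as one block. By the maximality of $b$, the other variable monomials of $w$ vanish on $\tilde{z}_b \times y_{I_b}$. The monomials that are not variable take values independent of $t$. By (\ref{equation:diagonal}), the value of $b$ is a nonzero multiple of $t$. Hence $\Delta(w)$ is not constant.
\end{proof}

\subsection{Rigid classes of odd weight}

Let $q \geq 3$ be odd. The Vey monomial $\tau_q s_q$ has degree $4q-1$ and is rigid. Its cycle is $\partial (D_q \times D_q)$, and in the metric case the block $D_q$ has rank $2^{q-1}$. Combining (\ref{equation:regulator}) and (\ref{equation:diagonal}), we obtain an explicit value.

\begin{corollary}
For every odd $q \geq 3$, the rigid class $\tau_q s_q \in H^{4q-1}(WO_q)$ is nonzero for a real foliated bundle of rank $2^q$ over a foliation of codimension $q$. On a suitable rational homology class it takes the value
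\[
2 \left( (q-1)! \int_\Sigma \tau_q(E) \right)^2,
\]
where $E$ is the flat $\SL_q(\Q)$-bundle of Lemma \ref{lemma:bordism}.
\end{corollary}

\end{document}
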